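\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bT}{\mathbf T}
\newcommand{\sD}{\mathsf D}
\newcommand{\dH}{\dot H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\lam}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Pp}{\Pi^\perp}
\newcommand{\eqdef}{\overset{\rm def}{=}}
\renewcommand{\Re}{\operatorname{Re}}
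\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Subcritical defocusing blow-up on the Heisenberg group]
{Stable blow-up for defocusing energy-subcritical Schr\"odinger equations on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing Schr\"odinger equation with nonlinearity $|u|^{p-1}u$ on the Heisenberg group $\HH^1$. It is energy-subcritical when $p<3$. For every $p<3$ close enough to $3$, we prove that an open set of radial data, containing arbitrarily small smooth compactly supported functions, gives rise to solutions whose supremum becomes infinite in finite time, at the exact rate $(T-t)^{-1/(3p-7)}$.

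The singularity is caused by radiation. A solitary wave carried by one half-line of the frequency space loses its mass to all the other half-lines, near the point where they meet. As it keeps its momentum, it has to shrink.
\end{abstract}

\maketitle

\section*{Introduction}

The Cauchy problem for the defocusing Schr\"odinger equation
$$
i\partial_tu+\Delta u=|u|^{p-1}u
$$
on $\R^n$ is well understood in the energy-subcritical range $(n-2)(p-1)<4$ (see \cite{GV,Kato}). The conserved mass and energy control the $H^1$ norm, and dispersion provides an existence time that depends only on this norm. Hence all solutions are global. The same scheme applies on compact surfaces \cite{BGT}. Singularities of defocusing Schr\"odinger equations were discovered much later by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Recent preprints treat low dimensions \cite{BCGS} and stable blow-up on a torus of dimension twelve \cite{OAI}. All these examples are energy-\emph{supercritical}.

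The purpose of this paper is to show that on the Heisenberg group, a defocusing sign and a subcritical power do not prevent blow-up, even for small data. We use the following conventions. The group $\HH^1$ is $\R^2\times\R$ with the product
$$
(x,s)\cdot(x',s')=\bigl(x+x',\,s+s'+2x_2x_1'-2x_1x_2'\bigr),
$$
and its sub-Laplacian is $\Delta_\HH\eqdef(\partial_{x_1}+2x_2\partial_s)^2+(\partial_{x_2}-2x_1\partial_s)^2$. We study
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\tfrac14\Delta_\HH u=|u|^{p-1}u,\qquad u_{|t=0}=u_0.
\end{equation}
Since the homogeneous dimension is $4$, the equation is energy-subcritical for $p<3$.

Bahouri, G\'erard and Xu \cite{BGX} observed that the linear equation does not disperse: it is a superposition of transport equations in the variable $s$. Substitutes for the Strichartz estimates were obtained in \cite{BBG,BG}, but they do not give a Cauchy theory in the energy space. The nonlinear problem led G\'erard and Grellier to introduce the cubic Szeg\H o equation as a model \cite{GG}. For the focusing cubic equation on $\HH^1$, Gassot \cite{Gassot1,Gassot2} constructed traveling waves, identified their limit as the speed tends to $1$ and proved stability results. The global existence of smooth solutions is recorded as an open problem in these two papers. We give a negative answer for \eqref{NLS}, for an interval of subcritical exponents. We know of no earlier example of blow-up from smooth data for a defocusing energy-subcritical Schr\"odinger equation.

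The mechanism can be read on the frequency space of Bahouri, Chemin and Danchin \cite{BCD}. For radial functions, this space is the completion of a countable family of half-lines, and the linear flow transports each of them at its own speed. A small solution living on one half-line approximately solves an equation of Szeg\H o type, which has solitary waves. If $p<3$, the phase of these waves rotates. In the defocusing case the rotation is in resonance with waves of very low frequency on all the other half-lines. Now the half-lines have a common origin, where the Fourier transform is continuous and equal to the integral. So one number, the integral of the nonlinearity, couples the solitary wave to all of them. The emitted waves carry away mass but almost no momentum. As the width of the solitary wave is proportional to the ratio of its mass to its momentum, the wave collapses.

Radiation damping governed by a nonlinear Fermi golden rule goes back to \cite{Sigal,BP,SW}, where it makes oscillations decay. The approximation by a Szeg\H o type equation was used in \cite{GLPR,Gassot1}, and the distance to a critical exponent serves as a small parameter in \cite{MRS}. We borrow these three ideas.

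\section{Results}\label{s:results}

All functions in this paper are radial. This means that they depend only on $z=s+iy$, where $y=|x|^2$. We view them as functions on the upper half-plane $\C_+$ with the measure $dz=ds\,dy$, and we write $\la f,g\ra=\int f\bar g\,dz$ and $\nabla=(\partial_s,\partial_y)$. We set
$$
\Delta\eqdef\tfrac14\Delta_\HH=\partial_y\,y\,\partial_y+y\partial_s^2,\quad D\eqdef-i\partial_s,\quad\Lambda\eqdef s\partial_s+y\partial_y,\quad\rho\eqdef1-iz,\quad r\eqdef|\rho|,
$$
and $N(u)\eqdef|u|^{p-1}u$. We denote by $\cS^m$ the space of smooth functions on $\ov{\C_+}$ such that $|\partial^\alpha f|\leq C_\alpha r^{m-|\alpha|}$ for all $\alpha$.

Let us recall the Fourier transform of \cite{BCD} in the radial case. It is convenient to label the frequencies by the couples $(k,\lam)$ of $\Z\times\R$ such that
$$
E\eqdef(2k+1)\lam>0.
$$
Define $n\geq0$ by $2n+1=|2k+1|$, and let $\cL_n(x)=e^{-x/2}L_n(x)$ be the Laguerre function. Then
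\begin{equation}\label{fourier}
\wh f(k,\lam)=\int e^{-i\lam s}\cL_n(2|\lam|y)f(z)\,dz,\qquad
f(z)=\frac1\pi\sum_k\int e^{i\lam s}\cL_n(2|\lam|y)\wh f(k,\lam)\,|\lam|\,d\lam.
\end{equation}
The operators $-\Delta$, $D$ and $\Lambda+2$ become $E$, $\lam$ and $-\lam\partial_\lam$. The Sobolev norms are
$$
\|f\|_{\dH^m}^2=\frac1\pi\sum_k\int E^m|\wh f(k,\lam)|^2|\lam|\,d\lam,
$$
and $H^m=L^2\cap\dH^m$ for $m\geq0$. In particular, $\|f\|_{\dH^1}=\|y^{1/2}\nabla f\|_{L^2}$. The continuity of the Fourier transform at the origin of the frequency space takes the form (see \eqref{laguerre})
\begin{equation}\label{origin}
\Bigl|\wh f(k,\lam)-\int f\,dz\Bigr|\leq CE^{1/2}\|r^{1/2}f\|_{L^1}.
\end{equation}
The projector on the half-line $k=0$ is the Bergman projector onto holomorphic functions:
$$
\Pi f(z)=-\frac1\pi\int\frac{f(z')}{(z-\bar z')^2}\,dz',\qquad\Pp\eqdef{\rm Id}-\Pi.
$$

The local theory is elementary, and is proved in the appendix.

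\begin{proposition}\label{local}
Let $2<p<3$ and $u_0\in H^3$. Then \eqref{NLS} has a unique maximal solution in $C([0,T);H^3)\cap C^1([0,T);H^1)$. It conserves $\|u\|_{L^2}^2$ and $\|u\|_{\dH^1}^2+\frac2{p+1}\|u\|_{L^{p+1}}^{p+1}$. If $T$ is finite, then its $H^3$ norm is unbounded.
\end{proposition}

The blow-up profile is given by the next statement.

\begin{proposition}\label{profile}
For every $p<3$ close enough to $3$, there exist $\omega>0$ and a holomorphic function $Q$ in $\cS^{-2}$ such that
\begin{equation}\label{eqQ}
(D+\omega)Q=\Pi N(Q),\qquad\inf r^2|Q|>0\quad\hbox{and}\quad q\eqdef\int N(Q)\,dz\neq0.
\end{equation}
\end{proposition}

With this profile we associate the positive constant
$$
\Gamma\eqdef\frac{\pi^2}6\,\frac{\omega|q|^2}{\|Q\|_{L^2}^2}\cdotp
$$
Here is our main result.

\begin{theorem}\label{main}
There exists $p_0<3$ such that, for every $p$ in $(p_0,3)$, there is an open set $\cU$ of radial functions in $H^3$ with the following properties.
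\begin{enumerate}
\item[(i)] For all $m\geq0$ and $\e>0$, the set $\cU$ contains a function of $C_c^\infty(\HH^1)$ whose $H^m$ norm is less than $\e$.
\item[(ii)] For every $u_0$ in $\cU$, the solution of \eqref{NLS} has a finite lifespan $T$, and
$$
u(t,z)=a(t)\,\bigl(Q+h(t)\bigr)\Bigl(\frac{z-t-s_0(t)}{\mu(t)}\Bigr)
$$
with $a(t)\in\C$, $\mu(t)>0$ and $s_0(t)\in\R$. When $t$ tends to $T$, the norm $\|h(t)\|_{L^\infty}$ tends to $0$, the position $s_0(t)$ converges, $|a(t)|^2\mu(t)$ tends to some $\mathfrak p>0$, and
\begin{equation}\label{law}
\mu(t)^{\frac{3p-7}2}\sim\frac{3p-7}2\,\Gamma\,\mathfrak p^{\frac32(p-1)}\,(T-t).
\end{equation}
In particular, $\|u(t)\|_{L^\infty}\sim C\,(T-t)^{-\frac1{3p-7}}$ for some $C>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The solution remains bounded in $H^1$. As $|a|^2\mu$ has a positive limit, a fixed amount of kinetic energy concentrates at one point. So the solution has no continuation past $T$ that is continuous with values in $H^1$.
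\end{remark}

\begin{remark}
The exponent $p_0$ comes from a compactness argument and is not explicit. The law \eqref{law} suggests that the natural range is $7/3<p<3$, but we do not prove this. Stability is proved under radial perturbations only.
\end{remark}

Let us describe the proof and the organization of the paper. After replacing $u(t,z)$ by $u(t,z+t)$, which we do from now on, the equation reads
\begin{equation}\label{eqL}
i\partial_tu=Lu+N(u)\quad\hbox{with}\quad L\eqdef-\Delta-D.
\end{equation}
The symbol of $L$ is $2k\lam$. It vanishes for $k=0$ and is comparable to $E$ otherwise. The function $e^{-i\omega t}Q(z-t)$ solves the reduced equation $i\partial_tu=\Pi N(u)$.

In Section~\ref{s:profile} we construct $Q$ by bifurcation from the case $p=3$. In Section~\ref{s:linear} we write the linearized reduced equation as a transport equation with a compact perturbation, and show that the resulting Volterra equation has an integrable resolvent. This is where the explicit structure of the case $p=3$ is needed. Section~\ref{s:waves} deals with the waves emitted on the half-lines $k\neq0$. In Section~\ref{s:remainder} we control the remainder, by pointwise estimates for $k=0$ and by Sobolev estimates for $k\neq0$. The law \eqref{law} is derived in Section~\ref{s:rate}. The appendix gathers the basic inequalities.

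\section{The construction of the profile}\label{s:profile}

We begin with the case $p=3$ and $\omega=0$. Let $l_j(\lam)\eqdef\cL_j(2\lam)$ and
$$
e_j(z)\eqdef\int_0^\infty e^{i\lam z}l_j(\lam)\,d\lam=\frac1\rho\Bigl(1-\frac2\rho\Bigr)^j.
$$
These functions form an orthogonal basis of $\Pi\dH^1$, with $\la De_j,e_j\ra=\pi/2$. The map $1-2/\rho$ sends $\C_+$ onto the unit disc, with Jacobian $4r^{-4}$. A bounded holomorphic function has an expansion $w=\sum w_je_j$, given by the Taylor series of $\rho w$. Integration over the disc yields
\begin{equation}\label{diag}
\la4r^{-2}w,e_j\ra=\frac{\pi w_j}{j+1}\quad\hbox{and}\quad\la2\rho^{-2}\bar w,e_j\ra=\frac\pi2\,\delta_{j,0}\,\bar w_0.
\end{equation}
Hence $Q_*\eqdef\sqrt2/\rho$ satisfies $DQ_*=\Pi(|Q_*|^2Q_*)$, and the kernel in $\Pi\dH^1$ of the linearized operator $w\mapsto Dw-\Pi(4r^{-2}w+2\rho^{-2}\bar w)$ is the real span of $ie_0$, $e_1$ and $ie_1$. These two facts are due to Gassot \cite{Gassot1}.

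\begin{proof}[Proof of Proposition~\ref{profile}]
The constants in this proof are uniform for $p$ close to $3$ and small $\omega\geq0$. Let $\cS_j^m$ be the analogue of $\cS^m$ with finite H\"older regularity $C^{j+1/2}$ (see the appendix). For holomorphic $F$, set
$$
R_\omega F(z)\eqdef\int_0^\infty e^{-\omega x}F(z+ix)\,dx,\quad\hbox{so that}\quad(D+\omega)R_\omega F=F.
$$
If $F$ is in $\cS_j^{-2}$, then $r(1+\omega r)R_\omega F$ is bounded in $\cS^0_j$. Moreover $R_\omega F$ is bounded in $\cS_{j+1}^{-1}$, because $DR_\omega F=F-\omega R_\omega F$. For $F_*\eqdef DQ_*=\sqrt2\rho^{-2}$, a rotation of the contour gives
$$
R_\omega F_*=\sqrt2\int_0^\infty\frac{\lam e^{-\lam\rho}}{\lam+\omega}\,d\lam=\frac{\sqrt2}\rho\int_0^\infty\frac{xe^{-x}}{x+\omega\rho}\,dx.
$$
The last integrand stays in one quadrant. Therefore $|R_\omega F_*|\approx r^{-1}(1+\omega r)^{-1}$.

Let $\cF$ be the Banach space of holomorphic functions in $\C\rho^{-2}\oplus\cS_1^{-5/2}$. For $F$ close to $F_*$ in $\cF$, the quotient $R_\omega F/R_\omega F_*$ is close to $1$ in $\cS^0_1$. Thus
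$$
N(R_\omega F)=N(R_\omega F_*)\,N(R_\omega F/R_\omega F_*)
$$
and its first two differentials in $F$ are bounded in $\cS_1^{-11/4}$. On bounded parts of $\C_+$, they depend continuously on $(F,\omega,p)$, including at $\omega=0$. By Lemma~\ref{bergman}, the map
$$
\Psi(F,\omega,p)\eqdef F-\Pi N(R_\omega F)
$$
and its differential in $F$ are therefore continuous with values in $\cF$. This differential is a compact perturbation of the identity, since the second term gains both regularity and decay.

We restrict $\Psi$ to the functions such that $F(-\bar z)=\ov{F(z)}$, that is, to real coefficients in the basis $(e_j)$. At $(F_*,0,3)$, the differential has kernel $\R De_1$ and range $\{\la F,e_1\ra=0\}$. The implicit function theorem gives $F$ close to $F_*$ and a real number $\beta$, both continuous in $(\omega,p)$, such that $\Psi(F,\omega,p)=\beta De_1$. Set $Q\eqdef R_\omega F$. Then
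\begin{equation}\label{sizeQ}
|Q|\approx r^{-1}(1+\omega r)^{-1}\quad\hbox{and}\quad r|\nabla Q|\lesssim|Q|.
\end{equation}
For $\omega>0$, we pair the equation with $(2\Lambda+1)Q$ and get
$$
\beta\Re\la De_1,(2\Lambda+1)Q\ra=\frac{3-p}{p+1}\int|Q|^{p+1}dz-\omega\|Q\|_{L^2}^2.
$$
The coefficient of $\beta$ is not zero, because $(2\Lambda+1)Q_*=-\sqrt2e_1$. By \eqref{sizeQ}, the integral is comparable to $1$ and the last term to $\omega|\log\omega|$. So, for $p<3$ close to $3$, the intermediate value theorem gives $\omega>0$ such that $\beta=0$, and
\begin{equation}\label{omega}
\omega|\log\omega|\approx3-p.
\end{equation}
If $F$ is in $\cS_j^{-2}$, then $N(Q)$ is in $\cS_{j+1}^{-5/2}$, and thus $F$ is in $\cS^{-2}_{j+1}$. Hence $Q$ belongs to $\cS^{-2}$. Finally, as $p$ tends to $3$, the number $q$ tends to $\int|Q_*|^2Q_*\,dz=\sqrt2\,\pi$.
\end{proof}

We write the real-linear operator $N'(Q)$ as $Vw=V_1w+V_2\bar w$, where $V_1=\frac{p+1}2|Q|^{p-1}$ is real. The following bounds are uniform as $p$ tends to $3$:
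\begin{equation}\label{uniform}
|V_j|+r|\nabla V_j|\lesssim r^{-2}\quad\hbox{and}\quad\sup_y\int_\R|(\Lambda+1)Q|\,ds\lesssim1.
\end{equation}
The first one follows from \eqref{sizeQ}, since $\omega^{p-3}$ is bounded by \eqref{omega}. For the second one, write
$$
(\Lambda+1)Q=R_\omega(\Lambda+2)F-\omega R_\omega Q.
$$
The first term is $O(r^{-3/2})$, because $(\Lambda+2)\rho^{-2}=2\rho^{-3}$. By \eqref{sizeQ}, the second term contributes at most $C\int_0^\infty\omega e^{-\omega x}\log(2+(\omega x)^{-1})\,dx$, which does not depend on $\omega$.

\section{The linearized flow around the profile}\label{s:linear}

\subsection{Reduction to a transport equation}
Let $\cW$ be the space of continuous functions on $\ov{\C_+}$ such that $\|w\|_\cW\eqdef\sup r^{-3/2}|w|$ is finite, considered as a real Banach space. We also use the local norms
$$
[f](z)\eqdef\|f\|_{W^{1,4}(\C_+\cap\{|z'-z|<1\})}\quad\hbox{and}\quad[f]_\infty\eqdef\sup_z\,[f](z),
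$$
where $W^{1,4}$ is the Euclidean Sobolev space. It is an algebra, embedded in $C^{1/2}$. Set
\begin{equation}\label{defC}
\cC w(z)\eqdef\frac{2i}\pi\int y'\biggl(\frac{(\bar w\,\partial V_2)(z')}{(z-\bar z')^2}-\frac{(w\,\bar\partial V_1)(z')}{(z-z')(z-\bar z')}\biggr)dz'.
\end{equation}
Since $2iy'=(z-\bar z')-(z-z')$, we have $\bar\partial\,\cC w=-w\,\bar\partial V_1$. The kernels vanish for $y'=0$, and an integration by parts shows that
\begin{equation}\label{commutator}
\Pi Vw=V_1w+\cC w\quad\hbox{if $w$ is bounded and holomorphic.}
\end{equation}
For fixed $p$ close to $3$, we have $|w\nabla V_j|\lesssim r^{-13/4}\|w\|_\cW$. Hence
\begin{equation}\label{boundC}
[\cC w](z)\lesssim r^{-2}\|w\|_\cW.
\end{equation}
Indeed, the region $|z-z'|\geq2$ is estimated by taking absolute values. In the other region we use the $L^4$ boundedness of the Beurling transform and of the operator with kernel $|z-\bar z'|^{-2}$.

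By \eqref{commutator}, the operator
$$
\cA\eqdef\partial_s+i\omega-iV_1-i\cC
$$
coincides on bounded holomorphic functions with the generator $i(D+\omega-\Pi V)$ of the linearized flow. The symmetries of the reduced equation are generated by $(Z_1,Z_2,Z_3,Z_4)\eqdef(1,i,\Lambda,\partial_s)$. Let $\cN$ be the real span of the $Z_jQ$. This space is invariant under $\cA$, because
$$
\cA(iQ)=\cA\partial_sQ=0,\qquad\cA Q=(1-p)(\partial_s+i\omega)Q,\qquad\cA\Lambda Q=\partial_sQ.
$$
The symplectic form $\Im\la\cdot,\cdot\ra$ is nondegenerate on $\cN$. Indeed, it vanishes on $(iQ,\partial_sQ)$, and its matrix between $(iQ,\partial_sQ)$ and $(Q,\Lambda Q)$ has determinant $\frac12\|Q\|_{L^2}^2\la DQ,Q\ra$.

Fix functions $\xi_j$ in $C_c^\infty(\C_+)$ such that $\Re\la Z_iQ,\xi_j\ra=\delta_{i,j}$, and define
\begin{align*}
\cB w&\eqdef-i\cC w-\sum_{j=1}^4\Re\la(\cA+1)w,\xi_j\ra\,Z_jQ,\\
U(x)f(z)&\eqdef\exp\Bigl(i\omega x-i\int_0^xV_1(z+x')\,dx'\Bigr)f(z+x),\qquad K(x)\eqdef U(x)\cB.
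\end{align*}
The operator $\cB$ also satisfies \eqref{boundC}. Thus $K(x)$ is compact on $\cW$, depends continuously on $x$ in operator norm, and has norm $O((1+x)^{-3/2})$ for $x\geq0$. The aim of this section is to prove the following result.

\begin{proposition}\label{volterra}
If $p<3$ is close enough to $3$, there exists $R$ in $L^1(\R_+;\mathcal L(\cW))$ such that, for continuous $w$ and $b$,
$$
w(\tau)=b(\tau)+\int_0^\tau K(x)w(\tau-x)\,dx\quad\Longrightarrow\quad w(\tau)=b(\tau)+\int_0^\tau R(x)b(\tau-x)\,dx.
$$
\end{proposition}

\subsection{The absence of modes}
We call a \emph{mode} a function $w(\tau)=e^{\gamma\tau}w^++e^{\bar\gamma\tau}w^-$ with $\Re\gamma\geq0$, where $w^\pm$ are holomorphic, continuous on $\ov{\C_+}$, and satisfy
\begin{equation}\label{outgoing}
|w^\pm(z)|\lesssim\int_0^\infty r(z+x)^{-2}\,dx.
\end{equation}
If $\gamma$ is real, we take $w^+=w^-$. A mode is $O((1+y)^{-1})$, so it can be paired with the elements of $\cN$.

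\begin{lemma}\label{nomode}
Let $p<3$ be close enough to $3$. A mode that solves $\partial_\tau w=\cA w$ and is symplectically orthogonal to $\cN$ is zero.
\end{lemma}

\begin{proof}
Otherwise, there is a sequence of exponents tending to $3$ and of such modes, normalized by $\sup(|w^+|+|w^-|)=1$. We omit the index of the sequence and extract subsequences freely. Set $S^\pm\eqdef V_1w^\pm+V_2\ov{w^\mp}$, $c^+\eqdef-\omega-i\gamma$ and $c^-\eqdef-\omega-i\bar\gamma$. Then $\Im c^\pm\leq0$ and
\begin{equation}\label{modeeq}
(D-c^\pm)w^\pm=\Pi S^\pm.
\end{equation}

\noindent\emph{Passing to the limit.}
As $w^\pm$ tends to $0$ when $s\to+\infty$, we may integrate the equation $\partial_\tau w=\cA w$ along horizontal lines. Since $V_1$ is real, \eqref{defC} and \eqref{uniform} give, with a uniform constant,
$$
|w^\pm(z)|\lesssim\int\frac{y'}{y+y'}\log\frac{2(y+y')}{|y-y'|}\,\bigl(r^{-3}(|w^+|+|w^-|)\bigr)(z')\,dz'.
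$$
It follows that $|w^\pm|\lesssim(1+y)^{-3/4}$ and, by the Cauchy--Schwarz inequality, that $\int r^{-3}(|w^+|+|w^-|)^2dz\gtrsim1$. By Montel's theorem, $(w^+,w^-)$ converges locally uniformly in $\C_+$ to a \emph{nonzero} limit. The functions $S^\pm$ converge in $L^2$ and in $L^1(r^{1/2}dz)$. By \eqref{modeeq}, the sequence $\gamma$ is bounded, so we may assume that it converges.

The functions $G^\pm\eqdef\wh{S^\pm}(0,\cdot)$ converge in $C^{1/2}(\R_+)\cap L^2((1+\lam)d\lam)$. Dropping the sign $\pm$, we get from \eqref{modeeq} and \eqref{outgoing} that
\begin{equation}\label{repr}
w(z)=-i\int_0^\infty e^{-icx}\,\Pi S(z+x)\,dx=\frac1\pi\int_0^\infty e^{i\lam z}\lam g(\lam)\,d\lam\quad\hbox{with}\quad g\eqdef\frac G{\lam-c+i0}\cdotp
\end{equation}
The last expression of $w$ passes to the limit. Write $G_j\eqdef\int Gl_j\,d\lam$, and similarly for $g$ and $\lam g$. Then $w_j=\frac2\pi(\lam g)_j$ and $G_j=\la S,e_j\ra$. In the limit, \eqref{diag} gives
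\begin{equation}\label{coeff}
G_j^\pm=\frac2{j+1}(\lam g^\pm)_j+\delta_{j,0}\,\ov{(\lam g^\mp)_0}.
\end{equation}
We are going to show that the limit is zero, which is a contradiction.

\smallskip\noindent\emph{The case where the limit of $\gamma$ is not $0$.}
We work with the limit functions. We have $c^-=-\ov{c^+}\neq0$ and $G_j=(\lam g)_j-cg_j$. For $j=1$, \eqref{coeff} gives $g_1=0$. Since $2\lam l_0=l_0-l_1$, we get $2(\lam g)_0=g_0$, and the equations for $j=0$ read
$$
2c^+g_0^+=-(g_0^++\ov{g_0^-})=-2c^+\ov{g_0^-}.
$$
Hence $g_0^\pm=0$ and $w_0^\pm=0$. As $-(\lam l_j')'+(\lam+1)l_j=2(j+1)l_j$, Relation \eqref{coeff} now says that
\begin{equation}\label{rayleigh}
-(\lam G')'+(\lam+1)G=\frac{4\lam G}{\lam-c+i0}\quad\hbox{on }(0,\infty).
\end{equation}
Because $w_0^\pm=0$, the number
$$
\frac1\pi\int_0^\infty\frac{\lam|G|^2}{\lam-c+i0}\,d\lam=\la w,S\ra=4\int r^{-2}|w|^2dz
$$
is real. If $c$ is not real, this forces $G=0$.

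If $c>0$, it forces $G(c)=0$. Then the right-hand side of \eqref{rayleigh} is locally integrable and $G$ is $C^1$ on $(0,\infty)$. Moreover $\lam G'$ has a limit at $0$, which is zero since $G$ is bounded. Multiplying \eqref{rayleigh} by $\bar G$ and integrating over $(0,c)$, we find that $G=0$ on $[0,c]$. Since $|G(\lam)|\leq(\lam-c)\sup_{[c,\lam]}|G'|$ for $\lam>c$, Gronwall's lemma gives $G=0$ everywhere.

If $c<0$, then \eqref{coeff} and Parseval's identity give
$$
0\leq\sum_{j\geq1}\frac{j-1}{j+1}\,|(\lam g)_j|^2=\frac c2\int_0^\infty\lam|g|^2d\lam,
$$
and again $G=0$.

\smallskip\noindent\emph{The case where $\gamma$ tends to $0$.}
Along the sequence, orthogonality to $Q$ and $iQ$ gives $\la w^\pm,Q\ra=0$. Let $G_Q\eqdef\wh{N(Q)}(0,\cdot)$. The product $G\ov{G_Q}$ is bounded in $C^{1/2}\cap L^1$, so that
$$
0=\int_0^\infty\frac{\lam\,G\,\ov{G_Q}}{(\lam-c+i0)(\lam+\omega)}\,d\lam=G(0)\,\bar q\,\log\frac1{\omega+|c|}+O(1).
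$$
Therefore $\int S^\pm dz=G^\pm(0)=0$ in the limit. There we also have $\lam g=G$, and \eqref{coeff} gives $G_j=0$ for $j\geq2$. Thus the limit is $w^\pm=x^\pm(e_0-e_1)$, and the equation for $j=0$ gives $x^++\ov{x^-}=0$.

We finally use orthogonality to $\psi\eqdef(\Lambda+1)Q$, which means that $\la w^+,\psi\ra=\ov{\la w^-,\psi\ra}$. By \eqref{repr},
$$
\la w,\psi\ra=\la S,Y\ra\quad\hbox{with}\quad Y(z)\eqdef i\int_0^\infty e^{i\bar cx}\psi(z-x)\,dx.
$$
By \eqref{uniform}, the holomorphic functions $Y$ are uniformly bounded. Moreover $(D-\bar c)Y=\psi$ tends to $\sqrt2\rho^{-2}$. So $Y$ tends to the sum of $\sqrt2e_0$ and a constant, and $\la w^\pm,\psi\ra$ tends to $\pi x^\pm/\sqrt2$. Hence $x^+=\ov{x^-}$, and $x^\pm=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{volterra}]
We use the operator-valued Paley--Wiener theorem (see \cite{Grip} or \cite[Chapter 0]{Pruss}). It states that a kernel $K$ in $L^1(\R_+;\mathcal L(\cW))$ has a resolvent kernel $R$ in the same space if ${\rm Id}-\int_0^\infty e^{-\gamma x}K(x)\,dx$ is invertible on the complexification of $\cW$ for every $\gamma$ with $\Re\gamma\geq0$.

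Suppose that invertibility fails for some $\gamma$. By compactness, there is a nonzero function $w(\tau)=e^{\gamma\tau}w^++e^{\bar\gamma\tau}w^-$ with values in $\cW$ such that $w(\tau)=\int_0^\infty K(x)w(\tau-x)\,dx$. It satisfies \eqref{outgoing} and
\begin{equation}\label{closedloop}
\partial_\tau w=\cA w-\sum_j\Re\la(\cA+1)w,\xi_j\ra Z_jQ.
\end{equation}
Applying $\bar\partial$, we get $(\partial_\tau-\partial_s-i\omega+iV_1)\bar\partial w=0$. Hence $\bar\partial w(\tau)=U(x)\bar\partial w(\tau-x)$, which tends to $0$ in the sense of distributions as $x\to+\infty$. So $w$ is a mode.

On modes, $\cA$ is skew-symmetric for the symplectic form. It thus commutes with the symplectic projection onto $\cN$. By \eqref{closedloop}, Lemma~\ref{nomode} applies to the difference between $w$ and its projection, so that $w(\tau)$ belongs to $\cN$. Finally, \eqref{closedloop} shows that $\Re\la w,\xi_j\ra$ is a multiple of $e^{-\tau}$. As it is bounded for $\tau\leq0$, it vanishes. Hence $w=0$, a contradiction.
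\end{proof}

Lemma~\ref{nomode} also provides a first-order correction of the profile. Set
$$
G_1\eqdef-L^{-1}\Pp N(Q).
$$
This function belongs to $\cS^{-1}$ by Lemma~\ref{bergman}.

\begin{cor}\label{corrector}
There is a holomorphic function $Q_1$ in $\cS^{-2}$ such that $(D+\omega)Q_1=\Pi V(Q_1+G_1)$.
\end{cor}

\begin{proof}
We have to solve $F-\Pi VR_\omega F=\Pi VG_1$ in $\cF$. The operator on the left is Fredholm of index $0$. By Lemma~\ref{nomode} and the symplectic projection, $R_\omega$ maps its kernel onto the real span of $iQ$ and $iDQ$. By symmetry, its range is then defined by the two conditions $\Re\la\cdot,iAQ\ra=0$, with $A\in\{1,D\}$. Since $V(iAQ)=iAN(Q)$ and $AL^{-1}\Pp$ is symmetric,
$$
\Re\la VG_1,iAQ\ra=-\Re\la L^{-1}\Pp N(Q),iAN(Q)\ra=0.
$$
So a solution exists. The regularity of $Q_1\eqdef R_\omega F$ is obtained as for $Q$.
\end{proof}

\section{The waves emitted by a shrinking source}\label{s:waves}

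From now on, we set $\kappa\eqdef1/100$ and $\sigma\eqdef(p-1)/2$. We fix $p$ such that the previous results hold and $0<3-p\leq\kappa/2$. Constants may depend on $p$.

\subsection{Moving frames}
Given parameters $a\in\C\setminus\{0\}$, $\mu>0$ and $s_0\in\R$ depending on time, we set
$$
\bT f(z)\eqdef a\,f\Bigl(\frac{z-s_0}\mu\Bigr),\qquad\tau\eqdef\int_0^t|a|^{2\sigma}dt',\qquad\eta\eqdef\mu|a|^{2\sigma},
$$
and we define $m=(m_1,\dots,m_4)$ in $\R^4$ by
$$
\partial_\tau a=(-i\omega+m_1+im_2)a,\qquad\partial_\tau\mu=-m_3\mu,\qquad\partial_\tau s_0=(1-m_4)\mu.
$$
Note that $|\partial_\tau\eta|\lesssim\eta|m|$ and $\partial_ts_0=\eta(1-m_4)$. In this frame, the time derivative becomes
$$
\sD\eqdef\bT^{-1}\partial_\tau\bT=\partial_\tau+\sD_0+\sum_jm_jZ_j\quad\hbox{with}\quad\sD_0\eqdef-i(D+\omega).
$$
The function $u=\bT v$ solves \eqref{eqL} if and only if
\begin{equation}\label{eqv}
i\sD v=\eta^{-1}Lv+N(v).
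\end{equation}
In what follows, a prime on a parameter denotes its value at time $\tau'$.

\begin{definition}
A Lipschitz path of parameters on $(-\infty,\tau_*)$ is \emph{admissible} if $m=0$ for $\tau<0$, if $1/2\leq\mu(0)\leq2$, and if for $0\leq\tau'\leq\tau<\tau_*$,
\begin{gather}
|m|\leq\eta^{2-3\kappa},\label{adm1}\\
\frac12\leq\frac{|a|^2\mu}{|a(0)|^2\mu(0)}\leq2,\qquad
\Bigl|\log\frac{\mu'}\mu-\Gamma\int_{\tau'}^\tau\eta^2\Bigr|\leq1+\frac\Gamma2\int_{\tau'}^\tau\eta^2.\label{adm2}
\end{gather}
\end{definition}

We consider an admissible path for which $\eta_0\eqdef\eta(0)$ is small enough. No constant will depend on the path. We have $|a|\approx|a(0)|\mu^{-1/2}$ and $\eta\approx\eta_0\mu^{1-\sigma}\lesssim\eta_0$.

We cut $[-\eta_0^{-2},\tau]$ into consecutive intervals $J_j$, called \emph{steps}, on each of which $\int\eta^2=1$ (the last one may be shorter). On $J_j$, the quantities $|a|$, $\mu$ and $\eta$ are comparable to constants $a_j$, $\mu_j$ and $\eta_j$, and $|J_j|\lesssim\eta_j^{-2}$. By \eqref{adm2}, the $\mu_j$ decrease geometrically. Since $1-\sigma\leq\kappa/4$, we get
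\begin{equation}\label{sum}
\sum_j\Bigl(\frac{a_j}{|a(\tau)|}\Bigr)^{1/2}\eta_j^\beta\lesssim\eta(\tau)^\beta\quad\hbox{for }|\beta|\leq5,\qquad\hbox{and}\qquad\sum_j\eta_j^\kappa\lesssim\eta_0^\kappa.
\end{equation}
For a source $F$ that vanishes when $\tau\leq-\eta_0^{-2}$, the retarded solution of $i\sD g=\eta^{-1}Lg+\Pp F$ is
$$
\cG F(\tau)\eqdef-i\,\bT^{-1}\int_{-\infty}^\tau e^{-i(t-t')L}\Pp\bT'F(\tau')\,d\tau'.
$$

\subsection{Two linear estimates}
The first estimate expresses that the components $k\neq0$ cross the source quickly. It is a variant, along a curve, of the estimates in $L^\infty_sL^2_t$ of \cite{BBG}.

\begin{lemma}\label{smoothing}
Let $J$ be a step and $g=\cG({\bf1}_J(F_1+F_2))$. With time norms taken on $J$ for the measure $d\tau$, we have
$$
\|g\|_{L^\infty\dH^1}+\eta^{-1/2}\|r^{-1}g\|_{L^2\dH^1}\lesssim\eta^{1/2}\|rF_1\|_{L^2\dH^1}+\|F_2\|_{L^1\dH^1}.
$$
If $F_2=0$ and $E_0\leq1$, then $\|{\bf1}_{E\leq E_0}\,g\|_{L^\infty\dH^1}\lesssim(E_0\eta)^{1/2}\|rF_1\|_{L^2\dH^1}$. Finally, a solution of the homogeneous equation with $\Pi g=0$ satisfies $\|r^{-1}g\|_{L^2\dH^1}\lesssim\eta^{1/2}\|g\|_{L^\infty\dH^1}$.
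\end{lemma}

\begin{proof}
We go back to the variables $(t,z)$, dilated so that $\mu\approx1$ on $J$, and we translate by $s_0(t)$. Then $d\tau\approx\eta\,dt$. It suffices to prove the same inequalities with $\eta=1$ for
$$
i\partial_tg=(L-\dot s_0D)g+\Pp F,\qquad|\dot s_0|\leq1.
$$
The term $F_2$ is handled by the homogeneous estimate and Minkowski's inequality, so we take $F=F_1$.

Set $g_k(t,S)\eqdef\int e^{i\lam S}\wh g(t,k,\lam)|\lam|\,d\lam$, and define $F_k$ likewise. Then $\|g\|_{\dH^1}^2\approx\sum_{k\neq0}|k|\,\|g_k\|_{L^2}^2$ and
$$
\partial_tg_k+(2k-\dot s_0)\partial_Sg_k=-iF_k.
$$
The speed is comparable to $k$. Integration along characteristics, with $S$ as a parameter, gives
$$
|k|^{1/2}\|g_k\|_{L^\infty_tL^2_S}+|k|\,\|g_k\|_{L^\infty_SL^2_t}\lesssim|k|^{1/2}\|g_k^{\rm in}\|_{L^2}+\|F_k\|_{L^1_SL^2_t},
$$
where $g^{\rm in}$ is the initial value. Now $\|F_k\|_{L^1_SL^2_t}^2\lesssim\|F_k\|_{L^2L^2}\|SF_k\|_{L^2L^2}$, and $\partial_\lam(\lam\wh F)$ is the transform of $-(\Lambda+1)F$. By the Cauchy--Schwarz inequality and \eqref{weighted},
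$$
\sum_{k\neq0}\|F_k\|_{L^1_SL^2_t}^2\lesssim\|F\|_{L^2\dH^1}\|(\Lambda+1)F\|_{L^2\dH^{-1}}\lesssim\|rF\|_{L^2\dH^1}^2.
$$
This gives the bound in $L^\infty\dH^1$. If we first apply to $F$ a smooth cut-off to $E\lesssim E_0$, then the first factor is replaced by $E_0\|F\|_{L^2\dH^{-1}}$, and the low-frequency bound follows.

The weighted bound is obtained by duality. Given a test function $h$, let $h_k$ be the inverse Fourier transform in $\lam$ of the even extension of $\wh h(k,\cdot)$. Then $\la g,h\ra$ is a multiple of $\sum_k\int g_k\bar h_k\,dS$. As above,
$$
\sum_{k\neq0}k^{-2}\|h_k\|_{L^1_SL^2_t}^2\lesssim\|h\|_{L^2\dH^{-1}}\|(\Lambda+2)h\|_{L^2\dH^{-3}}\lesssim\|rh\|_{L^2\dH^{-1}}^2.
$$
We conclude with the bound on $\sum k^2\|g_k\|_{L^\infty_SL^2_t}^2$.
\end{proof}

The second estimate is pointwise. If $F$ is in $\cS^{-3}$, then all the functions $\Delta^M(\Lambda+2)^jF$ belong to $L^1(r^{1/2}dz)$, and their integrals vanish when $j\geq1$. Using \eqref{origin}, we get for all $M$ and $j\geq1$,
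\begin{equation}\label{hatF}
|\wh F|\lesssim(1+E)^{-M}\quad\hbox{and}\quad|(\lam\partial_\lam)^j\wh F|\lesssim E^{1/2}(1+E)^{-M}.
\end{equation}

\begin{lemma}\label{pointwise}
If $\eta^{-1}F$ is bounded in $\cS^{-3}$ up to time $\tau$, then $\|\cG F(\tau)\|_{W^{1,\infty}}\lesssim\eta^{2-\kappa}$. If $F$ and $\partial_\tau F$ are bounded in $\cS^{-3}$ up to time $\tau$, then $\|(\cG F+\eta L^{-1}\Pp F)(\tau)\|_{W^{1,\infty}}\lesssim\eta^{2-\kappa}$.
\end{lemma}

\begin{proof}
We prove the first assertion under the weaker assumption that $f\eqdef\eta^{-1}F$ satisfies
\begin{equation}\label{weaker}
|\wh f|+|\lam\partial_\lam\wh f|\lesssim E^{-1}(1+E)^{-4}.
\end{equation}
Let $f_k$ be the term of index $k\neq0$ in the inversion formula \eqref{fourier}. By \eqref{laguerre} and one integration by parts, a dyadic piece $|\lam|\approx\delta$ contributes to $f_k$ at most
$$
C\,\frac\delta{|k|}\,(1+|k|\delta)^{-4}\min\Bigl(1,\frac{|k|^{1/2}}{\delta|s|}\Bigr)\cdotp
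$$
A derivative in $s$ or $y$ costs a factor $|k|\delta$. Take $\theta=\kappa/3$, bound the minimum by the power $1-\theta$ of its second argument, and sum over $\delta$. We get
$$
|f_k(z)|+|\nabla f_k(z)|\lesssim|k|^{-3/2}\,|s/k|^{\theta-1}.
$$
The operator $e^{-i(t-t')L}$ translates the component of index $k$ by $2k(t-t')$. On the step $J_j$, we use the variable $x=(s-2k(t-t')-s_0')/(k\mu_j)$. It ranges over an interval of length $O(\eta_j^{-3})$, and $d\tau'\approx\eta_j\,dx$. After summation over $k$, this step contributes $O(a_j|a|^{-1}\eta_j^{2-3\theta})$ to $\|\cG F(\tau)\|_{W^{1,\infty}}$. We conclude with \eqref{sum}.

For the second assertion, set $H\eqdef-\eta L^{-1}\Pp F$. Then $H=\cG F+i\cG(\sD H)$, and $\eta^{-1}\sD H$ satisfies \eqref{weaker}.
\end{proof}

\subsection{The field radiated by the profile}
Define
$$
P\eqdef Q+\eta Q_1,\qquad Y\eqdef Q_1+G_1,\qquad\Phi\eqdef N(Q)+\eta VY.
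$$
By \eqref{eqQ} and Corollary~\ref{corrector}, we have $(D+\omega)P=\Pi\Phi$. Fix a smooth function $\chi_0$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-1/2,\infty)$, and set
$$
g_1\eqdef\cG\bigl(\chi_0(\eta_0^2\tau)\Phi\bigr).
$$

\begin{proposition}\label{radiation}
The function $g_1(0)$ is bounded in every Sobolev space $H^M$, uniformly in $\eta_0$. For $\tau\geq0$, we have
\begin{gather}
\|g_1-\eta G_1\|_{W^{1,\infty}}+\|\sD g_1-\eta\sD_0G_1\|_{W^{1,\infty}}\lesssim\eta^{2-\kappa},\qquad\|\sD g_1\|_{\dH^1}\lesssim\eta^{-1/2},\label{g1}\\
\Im\la g_1,\Phi\ra=-\frac{\pi^2}{12}\,\omega|q|^2\eta^2+O(\eta^{9/4}),\qquad\Im\la g_1,D\Phi\ra=O(\eta^{9/4}).\label{FGR}
\end{gather}
\end{proposition}

\begin{proof}
Since $m=0$ for $\tau<0$, the function $g_1(0)$ is the image of $\Pp\Phi(0)$ by a Fourier multiplier bounded by $C(\eta_0^2+|(2k-\eta_0)\lam/\eta_0-\omega|)^{-1}$. The first assertion follows from \eqref{hatF} and the definition of the norms.

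Differentiating Duhamel's formula with respect to $t$, we get
$$
|a|^{2\sigma}\sD\cG F=\cG\bigl(|a|^{2\sigma}(\sD+2\sigma m_1)F\bigr).
$$
For $F=\chi_0\Phi$, we have $(\sD+2\sigma m_1)F=\chi_0\sD_0N(Q)+O(\eta)$ in $\cS^{-3}$. Moreover $|a'/a|^{2\sigma}$ and its derivative in $\tau'$ are bounded for $\tau'\leq\tau$. So the first bound of \eqref{g1} follows from Lemma~\ref{pointwise}. The second one follows from Lemma~\ref{smoothing} on each step and from \eqref{sum}.

Let us prove \eqref{FGR}. Fix $\tau$, and let $\Psi$ be $\Phi(\tau)$ or $D\Phi(\tau)$. Set
$$
x\eqdef(t-t')/\mu,\qquad\vartheta\eqdef\mu'/\mu,\qquad d\eqdef(s_0-s_0')/\mu,
$$
so that $|d|\leq x$. Plancherel's formula gives
\begin{gather*}
\la g_1,\Psi\ra=-i\eta\int_0^\infty\chi_0(\eta_0^2\tau')\,N(a'/a)\,\vartheta^2\,I(x,\vartheta,d)\,dx\quad\hbox{with}\\
I(x,\vartheta,d)\eqdef\frac1\pi\sum_{k\neq0}\int e^{-i\lam(2kx-d)}\,\wh{\Phi(\tau')}(k,\vartheta\lam)\,\ov{\wh\Psi(k,\lam)}\,|\lam|\,d\lam.
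\end{gather*}
The amplitude vanishes at $\lam=0$. By \eqref{hatF}, its second derivative is integrable, uniformly in $k$ and $\vartheta$. Two integrations by parts give $|I|\lesssim(1+x)^{-2}$. The same bound holds for $\vartheta\partial_\vartheta I$ and $\partial_dI$.

If $\vartheta$ is large, then a full step of scale comparable to $\mu'$ lies between $\tau'$ and $\tau$, so that $x\gtrsim\vartheta\eta'^{-3}\approx\vartheta^{3\sigma-2}\eta^{-3}$. Thus, in all cases,
$$
|N(a'/a)|\,\vartheta^2\approx\vartheta^{2-p/2}\lesssim1+(\eta^3x)^{3/4},
$$
and the region $x\geq\eta^{-3/2}$ contributes $O(\eta^{5/2})$. In the remaining region we have $\tau-\tau'\lesssim\eta^{-1/2}$ and $\chi_0=1$. There \eqref{adm1} gives $\Phi(\tau')=\Phi(\tau)+O(\eta^2)$ in $\cS^{-3}$ and
$$
|\vartheta-1|+|d-\eta x|+|N(a'/a)-e^{i\omega\eta x}|\lesssim\eta^{5/4}(1+\eta x).
$$
Freezing the parameters and restoring the tail of the integral, we obtain
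$$
\la g_1,\Psi\ra=-i\eta\int_0^\infty e^{i\omega\eta x}\bigl\la e^{-ix(L-\eta D)}\Pp\Phi,\Psi\bigr\ra\,dx+O(\eta^{9/4}).
$$
The product $\wh\Phi\,\ov{\wh\Psi}$ is real. Hence the imaginary part of the main term is
$$
-\omega\eta^2\sum_{k\neq0}\frac1{(2k-\eta)^2}\,\bigl(\wh\Phi\,\ov{\wh\Psi}\bigr)\Bigl(k,\frac{\omega\eta}{2k-\eta}\Bigr)\cdotp
$$
All the frequencies in this sum satisfy $E\lesssim\eta$. By \eqref{origin}, we have there $\wh\Phi=q+O(\eta^{1/2})$ and $\wh{D\Phi}=O(\eta)$. Since $\sum_{k\neq0}(2k)^{-2}=\pi^2/12$, the proof is complete.
\end{proof}

\section{The control of the remainder}\label{s:remainder}

Let $u=\bT v$ be a solution given by Proposition~\ref{local}. We decompose it as
\begin{equation}\label{decomp}
\Pi v=P+w,\qquad\Pp v=g_1+g_2,\qquad\hbox{with}\quad\Re\la w,\xi_j\ra=0\quad(1\leq j\leq4).
\end{equation}
As long as $\eta$ and $[w]_\infty$ are small, the four conditions determine $C^1$ parameters $(a,\mu,s_0)$ by the implicit function theorem. We extend them to $\tau<0$ by $m=0$. We assume that
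\begin{equation}\label{initial}
\|w(0)\|_{H^3}+\|g_2(0)\|_{H^3}\leq\eta_0^4.
\end{equation}
To measure $g_2$, we use the Besov norm $\|f\|_B\eqdef\sum_{j\in\Z}2^{j/2}\|{\bf1}_{2^j\leq E<2^{j+1}}f\|_{\dH^1}$. It is preserved by $e^{-itL}$, satisfies $\|\bT f\|_B\approx|a|\,\|f\|_B$, and by \eqref{bernstein},
\begin{equation}\label{besov}
\|f\|_{L^\infty}\lesssim\|f\|_B\lesssim E_0^{1/2}\|{\bf1}_{E\leq E_0}f\|_{\dH^1}+E_0^{-1/2}\|f\|_{\dH^3}\quad\hbox{for all }E_0>0.
\end{equation}

\begin{proposition}\label{bootstrap}
Assume that \eqref{initial} holds, that the path is admissible, and that on $[0,\tau_*)$,
\begin{equation}\label{hyp}
[w]_\infty\leq\eta^{2-2\kappa},\qquad\|g_2\|_B+\|g_2\|_{\dH^3}\leq\eta^{2+\kappa},\qquad\|\sD g_2\|_{\dH^1}\leq\eta^{3/2-8\kappa}.
\end{equation}
If $\eta_0$ is small enough, then \eqref{adm1} and \eqref{hyp} hold with their right-hand sides divided by $2$.
\end{proposition}

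The proof occupies the rest of this section. Since $v(0)$ is bounded in $H^3$, the conservation laws and \eqref{adm2} give
\begin{equation}\label{crude}
\|v\|_{\dH^1}\lesssim1\quad\hbox{and}\quad\|v\|_{L^2}\lesssim\mu^{-1/2}\lesssim\eta^{-C}.
\end{equation}
Set $h\eqdef v-Q=\eta Y+e$, where $e\eqdef w+(g_1-\eta G_1)+g_2$. By \eqref{g1}, \eqref{hyp} and \eqref{sobolev},
\begin{equation}\label{sizee}
[e-w]_\infty\lesssim\eta^{2-\kappa},\qquad[e]_\infty\lesssim\eta^{2-2\kappa},\qquad[h]\lesssim\eta r^{-1}+\eta^{2-2\kappa}.
\end{equation}
The source of the remainder is
$$
F\eqdef N(v)-\Phi=Ve+\cR\quad\hbox{with}\quad\cR\eqdef N(Q+h)-N(Q)-Vh.
$$
The function $N$ is homogeneous of degree $p\in(2,3)$ and smooth away from $0$. Distinguishing the cases $|h|\leq|Q|/2$ and $|h|>|Q|/2$, we get
\begin{equation}\label{taylor}
\begin{gathered}
|N^{(j)}(Q+h)-N^{(j)}(Q)-N^{(j+1)}(Q)h|\lesssim|Q|^{p-j-2}|h|^2\qquad(j=1,2),\\
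|N''(Q+h)-N''(Q)|\lesssim|Q|^{p-3}|h|.
\end{gathered}
\end{equation}
Recall that $|Q|\approx r^{-2}$. By the chain rule, it follows that
\begin{equation}\label{sizeR}
[\cR]\lesssim(r^{-2}+[h])^{p-2}\,[h]^2.
\end{equation}

\subsection{The holomorphic part}
By \eqref{eqv} and the relation $(D+\omega)P=\Pi\Phi$, we have
$$
\sD w=-i\Pi F-\sum_jm_jZ_jP-(\partial_\tau\eta)Q_1.
$$
By \eqref{sizee} and \eqref{sizeR}, $[F-Vw]\lesssim\eta^{2-\kappa}r^{-7/4}+\eta^5$. By \eqref{crude}, $\|F-Vw\|_{L^2}\lesssim\eta^{-C}$. We apply \eqref{localPi} with $R$ a large power of $\eta^{-1}$, and get
\begin{equation}\label{err}
[\Pi(F-Vw)]\lesssim\eta^{2-\kappa}r^{-3/2}+\eta^{9/2}.
\end{equation}
Differentiating the conditions in \eqref{decomp} now gives
$$
m_j=\Re\la(\cA+1)w,\xi_j\ra+O(\eta^{2-\kappa}).
$$
In particular $|m|\lesssim\eta^{2-2\kappa}$, which improves \eqref{adm1}. Using \eqref{commutator}, we obtain
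\begin{equation}\label{eqw}
\sD w=-iV_1w+\cB w+f,
\end{equation}
where $f$ satisfies the bound in \eqref{err}. Hence $[\sD w]_\infty\lesssim\eta^{2-2\kappa}$.

For $\bT w$, Equation \eqref{eqw} is an ordinary differential equation at each point. With $z'\eqdef(\mu z+s_0-s_0')/\mu'$, its solution is
\begin{equation}\label{duhamel}
w(\tau,z)=\Bigl(\frac{a'}a\,e^{-i\theta}w(\tau',z')\Bigr)_{|\tau'=0}+\int_0^\tau\frac{a'}a\,e^{-i\theta}(\cB w+f)(\tau',z')\,d\tau'.
\end{equation}
Here $\theta$ is the integral of $V_1$ along the characteristic between $\tau'$ and $\tau$, and is real. Since $\partial_\tau s_0\approx\mu$, we have $\int_{J_j}r(z')^{-3/2}d\tau'\lesssim1$ on each step. In particular $|\nabla_z\theta|\lesssim\sum_j\mu/\mu_j\lesssim1$. Because $\mu/\mu'\lesssim1$, composition with $z\mapsto z'$ is bounded for the norms $[\,\cdot\,]$. By \eqref{sum}, the initial value and $f$ contribute $O(\eta^{2-\kappa})$ to $[w]_\infty$. Therefore
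\begin{equation}\label{globalw}
[w(\tau)]_\infty\lesssim\eta^{2-\kappa}+\sum_j\frac{a_j}{|a|}\,\sup_{J_j\cap\R_+}\|w\|_\cW.
\end{equation}

It remains to estimate $\|w\|_\cW$. Fix a large $M$, and let $o(1)$ denote quantities that tend to $0$ with $\eta_0$ for fixed $M$. Given $\tau_2<\tau_*$, set $\tau_1\eqdef\max(0,\tau_2-M)$. For $\tau_1\leq\tau'\leq\tau\leq\tau_2$ and $x=\tau-\tau'$, we have
$$
a'/a=e^{i\omega x}+o(1)\quad\hbox{and}\quad z'=z+x+o(1)\,r(z).
$$
Since $\cB$ satisfies \eqref{boundC}, the operator applied to $w(\tau')$ in the integral of \eqref{duhamel} differs from $K(x)$ by $o(1)$ in $\mathcal L(\cW)$.

Consider next the contribution of $\cB w$ for $\tau'<\tau_1$, and set $\delta\eqdef1+\tau-\tau_1$. It is $O(\eta^{2-2\kappa})$ everywhere. If $r(z)\leq\delta/4$, then $\Re z'\gtrsim\delta\mu/\mu'$, so that the integral of $r(z')^{-2}$ over $J_j\cap[0,\tau_1]$ is $O((\delta\mu/\mu_j)^{-1/4})$. By \eqref{sum}, the norm of this contribution in $\cW$ is $O(\delta^{-1/4}\eta^{2-2\kappa})$. So, on $[\tau_1,\tau_2]$,
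$$
w(\tau)=b(\tau)+\int_0^{\tau-\tau_1}\!K(x)w(\tau-x)\,dx,\qquad\|b(\tau)\|_\cW\leq\bigl(C\delta^{-1/4}{\bf1}_{\tau_1>0}+o(1)\bigr)\eta(\tau_2)^{2-2\kappa}.
$$
Proposition~\ref{volterra} gives
$$
\frac{\|w(\tau_2)\|_\cW}{\eta(\tau_2)^{2-2\kappa}}\lesssim M^{-1/4}+\int_0^M\|R(x)\|\,(1+M-x)^{-1/4}dx+o(1).
$$
The right-hand side is as small as we wish if we take first $M$ large and then $\eta_0$ small. Together with \eqref{globalw} and \eqref{sum}, this improves the first inequality of \eqref{hyp}.

\subsection{The source of the other components}
Set $\zeta\eqdef\sD g_2$. For $\tau\geq0$, we have
\begin{equation}\label{eqg2}
i\sD g_2=\eta^{-1}Lg_2+\Pp F,\qquad(i\sD-\eta^{-1}L)(|a|^{2\sigma}\zeta)=|a|^{2\sigma}\Pp\bigl(N'(v)\zeta+F^\sharp\bigr),
\end{equation}
where $F^\sharp\eqdef N'(v)v^\sharp-(\sD+2\sigma m_1)\Phi$ and $v^\sharp\eqdef\sD(\Pi v+g_1)$. By \eqref{g1} and the bound on $\sD w$,
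$$
v^\sharp=\sD_0(Q+\eta Y)+e^\sharp\quad\hbox{with}\quad[e^\sharp]_\infty\lesssim\eta^{2-2\kappa}.
$$
Since $\|N(v)\|_{\dH^1}\lesssim1$, Equation \eqref{eqv} and the bound \eqref{g1} also give
\begin{equation}\label{vsharp}
\|v^\sharp\|_{\dH^1}\lesssim\eta^{-1/2}\quad\hbox{and}\quad\|\Pp v\|_{\dH^3}\lesssim\eta^{1/2}.
\end{equation}
Let $\chi$ be a smooth function of $\eta r$, equal to $1$ for $\eta r\leq1$ and to $0$ for $\eta r\geq2$.

\begin{lemma}\label{sources}
With all norms taken in $\dH^1$, we have
\begin{align*}
\|r\chi F\|+\|r\chi F^\sharp\|&\lesssim\eta^{2-6\kappa},&\|(1-\chi)F\|+\eta^{1/2}\|(1-\chi)F^\sharp\|&\lesssim\eta^{4-5\kappa},\\
\|r\chi N'(v)\zeta\|&\lesssim\eta^{-4\kappa}\|r^{-1}\zeta\|,&\|(1-\chi)N'(v)\zeta\|&\lesssim\eta^{9/4-3\kappa}\|\zeta\|.
\end{align*}
\end{lemma}

\begin{proof}
On the support of $\chi$, \eqref{sizee} gives $[h]\lesssim\eta^{1-2\kappa}r^{-1}$ and $[v]\lesssim\eta^{-2\kappa}r^{-2}$. As $N$ commutes with translations and changes of phase,
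\begin{multline*}
F^\sharp=N'(v)e^\sharp+\bigl(N'(v)-N'(Q)-N''(Q)h\bigr)\sD_0Q+N''(Q)(e,\sD_0Q)\\
+\eta\bigl(N'(v)-N'(Q)\bigr)\sD_0Y+O(|m|),
\end{multline*}
where the last term is measured in $\cS^{-3}$. By \eqref{taylor} and \eqref{sizeR}, we get $[F]+[F^\sharp]\lesssim\eta^{2-6\kappa}r^{-3}$ on the support of $\chi$. Since $\|r\chi F\|_{\dH^1}^2\lesssim\int r^3[\chi F]^2dz$, the first inequality follows.

On the support of $1-\chi$, we have $|v|+|v^\sharp|\lesssim\eta^{2-2\kappa}$. Hence
\begin{equation}\label{far}
|N'(v)|+|N''(v)|\,|v^\sharp|\lesssim\eta^{4-5\kappa}\quad\hbox{and}\quad|N''(v)|\lesssim\eta^{2-3\kappa}.
\end{equation}
The terms $(1-\chi)\Phi$ and $(1-\chi)\sD\Phi$ are $O(\eta^5)$ in $\dH^1$. So the second inequality follows from the chain rule, \eqref{crude} and \eqref{vsharp}. The derivatives of $\chi$ are handled by Hardy's inequality \eqref{sobolev}.

For the last two inequalities, we claim that
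\begin{equation}\label{multiplier}
\|y^{1/2}f\,\nabla e\|_{L^2}\lesssim\eta^{1/4}\|f\|_{\dH^1}.
\end{equation}
By interpolation between \eqref{crude} and \eqref{vsharp}, the function $e-w=\Pp v-\eta G_1$ is $O(\eta^{1/4})$ in $\dH^2$. Its contribution is thus controlled by \eqref{sobolev}. To treat $w$, split $f=f_1+f_2$ with $f_1\eqdef{\bf1}_{E\leq\eta^2}f$. By \eqref{bernstein}, $f_1$ contributes at most $C\eta\|w\|_{\dH^1}\|f\|_{\dH^1}$. For $f_2$, we use Cauchy's estimate $y|\nabla w|\lesssim[w]_\infty$ when $y\geq1$, and Sobolev's inequality on unit squares when $y\leq1$. Its contribution is at most
$$
C[w]_\infty\bigl(\|f_2\|_{L^2}+\|f_2\|_{\dH^1}\bigr)\lesssim\eta^{1-2\kappa}\|f\|_{\dH^1}.
$$
This proves \eqref{multiplier}.

Now, the coefficient $r^2\chi N'(v)$ is $O(\eta^{-4\kappa})$, and its gradient is $O(\eta^{-4\kappa}(r^{-1}+|\nabla e|))$. By \eqref{far}, the coefficient $(1-\chi)N'(v)$ is $O(\eta^{4-5\kappa})$, and its gradient is $O(\eta^{4-5\kappa}r^{-1}+\eta^{2-3\kappa}|\nabla e|)$. We conclude with Hardy's inequality and \eqref{multiplier}.
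\end{proof}

\subsection{End of the proof of Proposition~\ref{bootstrap}}
Let $J\subset\R_+$ be a step, and recall that $|J|\lesssim\eta^{-2}$. We apply Lemma~\ref{smoothing} to the second equation of \eqref{eqg2}, splitting the source with $\chi$. By Lemma~\ref{sources} and \eqref{hyp}, the source contributes at most a constant times
$$
X\eqdef\eta^{3/2-6\kappa}+\eta^{1/2-4\kappa}\|r^{-1}\zeta\|_{L^2(J;\dH^1)},
$$
and $\|r^{-1}\zeta\|_{L^2(J;\dH^1)}\lesssim\eta^{1/2}(\eta^{3/2-8\kappa}+X)$. For small $\eta_0$, it follows that $X\lesssim\eta^{3/2-6\kappa}$. The free flow preserves the $\dH^1$ norm, and $|a|^2\mu$ is comparable to a constant. Summing over the steps, and using \eqref{eqg2} and \eqref{initial} to bound $\zeta(0)$, we obtain
$$
\|\zeta(\tau)\|_{\dH^1}\lesssim\sum_j\Bigl(\frac{a_j}{|a|}\Bigr)^{2\sigma}\eta_j^{3/2-6\kappa}\lesssim\eta^{3/2-6\kappa}.
$$
The first equation of \eqref{eqg2} then gives $\|g_2\|_{\dH^3}\lesssim\eta(\|\zeta\|_{\dH^1}+\|F\|_{\dH^1})\lesssim\eta^{5/2-6\kappa}$.

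Finally, let $g_J\eqdef\cG({\bf1}_JF)$. An integration by parts in time expresses $\eta^{-1}Lg_J$ by means of two boundary values of $F$ and of the Duhamel integral that we have just estimated. Thus $\|g_J\|_{\dH^3}\lesssim\eta^{5/2-6\kappa}$ on $J$. Lemmas~\ref{smoothing} and~\ref{sources} also give
$$
\|{\bf1}_{E\leq E_0}\,g_J\|_{\dH^1}\lesssim E_0^{1/2}\eta^{3/2-6\kappa}+\eta^{2-5\kappa}.
$$
Taking $E_0=\eta^{2/3}$ in \eqref{besov}, we get $\|g_J\|_B\lesssim\eta^{13/6-6\kappa}$ on $J$. By \eqref{sum} and \eqref{initial}, $\|g_2\|_B\lesssim\eta^{13/6-6\kappa}$. All these exponents are larger than those of \eqref{hyp}, and the proposition is proved.\qed

\section{Computing the rate of collapse}\label{s:rate}

We measure the mass and the momentum of the solitary wave by
$$
\cM_A\eqdef\la AP,P\ra+2\Re\la w,AP\ra,\qquad A\in\{1,D\}.
$$

\begin{proposition}\label{drift}
Under the assumptions of Proposition~\ref{bootstrap}, we have $\cM_A=\la AQ,Q\ra+O(\eta)$ and
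$$
\partial_\tau\log\bigl(|a|^2\mu^2\cM_1\bigr)=-\Gamma\eta^2+O(\eta^{2+\kappa}),\qquad\partial_\tau\log\bigl(|a|^2\mu\,\cM_D\bigr)=O(\eta^{2+\kappa}).
$$
\end{proposition}

\begin{proof}
We split the integrals at a radius equal to a large power of $\eta^{-1}$, and use \eqref{sizee} inside and \eqref{crude} outside. This gives
\begin{equation}\label{logs}
\int r^{-2}|w|\,dz\lesssim\eta^{2-3\kappa}\quad\hbox{and}\quad\int r^{-2}|e|^2dz\lesssim\eta^3,
\end{equation}
whence the first assertion.

The quantities $|a|^2\mu^2\cM_1$ and $|a|^2\mu\cM_D$ are equal to $\la A\bT P,\bT P\ra+2\Re\la\bT w,A\bT P\ra$. Since $i\sD(P+w)=\Pi N(v)$, their logarithmic derivatives are $2\Sigma_A/\cM_A$, where
$$
\Sigma_A\eqdef\Im\la N(v),AP\ra+\Re\la w,A\sD P\ra.
$$
In the following identities, the sign $\equiv$ means equality up to $O(\eta^{5/2})$. Since $\sD P=-i\Pi\Phi+O(|m|)$ in $\cS^{-2}$, \eqref{logs} gives
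$$
\Re\la w,A\sD P\ra\equiv-\Im\la w,A\Phi\ra.
$$
Set $W\eqdef P+\eta G_1=v-e$. We have $|N(v)-N(W)-Ve|\lesssim(\eta r^{-1}+|e|)|e|$, so that
$$
\Im\la N(v),AP\ra\equiv\Im\la N(W),AP\ra+\Im\la Ve,AQ\ra.
$$
As $V$ is symmetric for $\Re\la\cdot,\cdot\ra$ and $V(iAQ)=iAN(Q)$,
$$
\Im\la Ve,AQ\ra=\Im\la e,AN(Q)\ra\equiv\Im\la e,A\Phi\ra.
$$
Next, $\Im\la N(W),AW\ra=0$ and $|N(W)-\Phi|\lesssim\eta^2r^{-p}$. Therefore
$$
\Im\la N(W),AP\ra=-\Im\la N(W),\eta AG_1\ra\equiv\Im\la\eta G_1,A\Phi\ra.
$$
Adding up, we find that $\Sigma_A\equiv\Im\la g_1+g_2,A\Phi\ra$. The result follows from \eqref{FGR} and from the bound $\|g_2\|_{L^\infty}\lesssim\eta^{2+\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For small $\alpha>0$, take the initial parameters $(a,\mu,s_0)=(\alpha,1,0)$, so that $\eta_0=\alpha^{2\sigma}$, and set
$$
u_\alpha\eqdef\alpha\bigl(P(0)+g_1(0)\bigr).
$$
For this datum, $w(0)=g_2(0)=0$. By continuity, \eqref{initial} holds in an open neighborhood of $u_\alpha$ in $H^3$. Let $\cU$ be the union of these neighborhoods. By Proposition~\ref{radiation}, $u_\alpha$ is $O(\alpha)$ in every Sobolev space. Assertion (i) follows from the density of smooth compactly supported functions.

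Let $u_0$ be in $\cU$. Inequalities \eqref{adm1}, \eqref{adm2} and \eqref{hyp} are strict at $\tau=0$. This follows from \eqref{initial}, from the conditions in \eqref{decomp} differentiated at $\tau=0$, and from \eqref{eqg2}, since the bound on $F$ uses only \eqref{crude} and \eqref{sizee}. Let $[0,\tau_*)$ be the largest interval on which the solution exists and these inequalities hold. Proposition~\ref{bootstrap} improves \eqref{adm1} and \eqref{hyp}. By \eqref{sum}, we have $\int\eta^{2+\kappa}d\tau\lesssim\eta_0^\kappa$, so that Proposition~\ref{drift} improves \eqref{adm2}.

Suppose that $\tau_*$ is finite. Then the parameters stay in a compact set, and $\Pp u$ is bounded in $\dH^3$ by \eqref{vsharp}. By \eqref{multiplier}, $N'(u)$ is uniformly bounded as an operator on $\dH^1$. Since $\partial_su$ solves the linearized equation, Gronwall's lemma bounds $\|\Pi u\|_{\dH^3}\leq\|\partial_su\|_{\dH^1}$. By Proposition~\ref{local}, the solution extends beyond $\tau_*$, and so do the inequalities. This is a contradiction. Hence $\tau_*=\infty$.

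The integral $\int_0^\infty\eta^2d\tau$ diverges, since otherwise \eqref{adm2} would bound $\mu$, and hence $\eta$, from below. So $\mu$ and $\eta$ tend to $0$, and $\|h\|_{L^\infty}$ tends to $0$ by \eqref{sizee}. By Proposition~\ref{drift}, $|a|^2\mu$ tends to some $\mathfrak p>0$. The function
$$
\tilde\mu\eqdef\mu\,\frac{\cM_1}{\cM_D}\,\frac{\la DQ,Q\ra}{\|Q\|_{L^2}^2}
$$
is equivalent to $\mu$ and satisfies
$$
\partial_t\log\tilde\mu=-(\Gamma+o(1))\,\eta^2|a|^{2\sigma}=-(\Gamma\,\mathfrak p^{3\sigma}+o(1))\,\tilde\mu^{2-3\sigma}.
$$
Thus the derivative of $\tilde\mu^{3\sigma-2}$ tends to $-(3\sigma-2)\Gamma\mathfrak p^{3\sigma}$. As $3\sigma-2=(3p-7)/2$ is positive, $\tau=\infty$ corresponds to a finite time $T$, and \eqref{law} holds. The position $s_0$ converges because $\partial_ts_0$ is bounded. Finally,
$$
\|u(t)\|_{L^\infty}\sim\|Q\|_{L^\infty}\,\mathfrak p^{1/2}\mu(t)^{-1/2},
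$$
so that $T$ is the lifespan of the solution. The theorem is proved.
\end{proof}

\appendix
\section{Useful tools and results}

\subsection{Laguerre functions}
We have
\begin{equation}\label{laguerre}
|\cL_n|\leq1,\qquad|\cL_n'|+|x\cL_n''|\lesssim2n+1,\qquad|x\cL_n'|\leq(n+1/2)^{1/2}.
\end{equation}
The first bound is classical. Set $\nu=n+1/2$. The second bound follows from the relations
$$
\cL_n'=-\frac12\cL_n-\sum_{j<n}\cL_j,\qquad(x\cL_n')'+\Bigl(\nu-\frac x4\Bigr)\cL_n=0,
$$
and from the three-term recurrence. For the last one, the derivative of $(x\cL_n')^2+x(\nu-x/4)\cL_n^2$ is $(\nu-x/2)\cL_n^2$, and $\int\cL_n^2=1$. This gives the bound for $x\leq4\nu$. Beyond this point, $|x\cL_n'|$ decreases.

\subsection{Functional inequalities}
We use the inequalities
\begin{equation}\label{sobolev}
\begin{gathered}
\|f\|_{L^4}+\|r^{-1/2}f\|_{L^2}\lesssim\|f\|_{\dH^1},\qquad\|y^{1/2}\nabla f\|_{L^4}\lesssim\|f\|_{\dH^2},\\
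\|\nabla f\|_{L^4}\lesssim\|\nabla f\|_{\dH^1}\lesssim\|f\|_{\dH^3}.
\end{gathered}
\end{equation}
The first line consists of the Sobolev and Hardy inequalities on $\HH^1$ (see \cite{Folland,GL}). In the second line, the bound on $\partial_sf$ is clear. By the formula for $\cL_n'$, the transform of $\partial_yf$ is $-|\lam|(\wh f_n+2\sum_{j>n}\wh f_j)$, where $\wh f_n$ is the coefficient of $\cL_n$. The bound on $\partial_yf$ is thus a discrete Hardy inequality. The Cauchy--Schwarz inequality in \eqref{fourier} gives
\begin{equation}\label{bernstein}
\|{\bf1}_{E\leq E_0}f\|_{L^\infty}\lesssim E_0^{1/2}\|f\|_{\dH^1}.
\end{equation}
By Hardy's inequality, a function $M$ such that $|M|+r|\nabla M|$ is bounded is a multiplier of $\dH^{\pm1}$. Applying this to $s/r$ and $y/r$, and using \eqref{sobolev}, we get
$$
\|r^{-1}f\|_{\dH^{-1}}+\|r^{-1}\Lambda f\|_{\dH^{-1}}\lesssim\|f\|_{\dH^1}\quad\hbox{and}\quad\|r^{-1}\Lambda f\|_{\dH^1}\lesssim\|f\|_{\dH^3}.
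$$
For the term $(y/r)\partial_yf$ of the first inequality, we used the dual Hardy inequality $\|F\|_{\dH^{-1}}\lesssim\|r^{1/2}F\|_{L^2}$. As the adjoint of $\Lambda$ is $-\Lambda-2$, duality yields
\begin{equation}\label{weighted}
\|F\|_{\dH^{-1}}+\|\Lambda F\|_{\dH^{-1}}\lesssim\|rF\|_{\dH^1}\quad\hbox{and}\quad\|(\Lambda+2)h\|_{\dH^{-3}}\lesssim\|rh\|_{\dH^{-1}}.
\end{equation}

\subsection{The operators $\Pi$ and $L^{-1}\Pp$}
The projector $\Pi$ is bounded on $L^4$, commutes with $\partial_s$ and has holomorphic values. So it is bounded on $W^{1,4}$. Splitting its kernel, we get for all $R\geq2$,
\begin{equation}\label{localPi}
[\Pi F](z)\lesssim\int_{|z-z'|\leq2R}\frac{[F](z')}{(1+|z-z'|)^2}\,dz'+R^{-1}\|F\|_{L^2}.
\end{equation}
The norm of $\cS_j^m$ is the supremum over $R\geq1$ of the $C^{j+1/2}$ norm of $R^{-m}f(R\,\cdot)$ on the set where $R\leq r(Rz)\leq4R$.

\begin{lemma}\label{bergman}
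For $2<m<3$, the map $F\mapsto\Pi F-\pi^{-1}\rho^{-2}\int F$ is bounded on $\cS_j^{-m}$. The operator $L^{-1}\Pp$ maps $\cS^{-3}$ into $\cS^{-1}$.
\end{lemma}

\begin{proof}
For $r(z)\approx R$, split $F$ smoothly into three parts, supported where $r\ll R$, $r\approx R$ and $r\gg R$. For the first part, the kernel of $\Pi$ differs from $\pi^{-1}\rho^{-2}$ by $O(r(z')R^{-3})$, which gives $O(R^{-m})$. The third part is $O(R^{-m})$ by direct integration. Derivatives are treated in the same way. For the second part, we rescale and use the boundedness of the Bergman projector on H\"older spaces.

The operator $L$ is a multiple of the Kohn Laplacian of $\HH^1$. Its relative inverse $L^{-1}\Pp$ is the convolution with a kernel that is smooth away from the origin and homogeneous of degree $-2$ (see \cite{GKS} or \cite[Chapter XIII]{Stein}). Since $r^{1/2}$ is comparable to a homogeneous norm at infinity, the same splitting gives the second assertion.
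\end{proof}

\subsection{Proof of Proposition~\ref{local}}
We follow Kato's method \cite{Kato}. Consider the set of functions $u$ on $[0,T]$ such that $u(0)=u_0$ and $\|u\|_{L^\infty H^3}+\|\partial_tu\|_{L^\infty H^1}\leq R$. It is complete for the distance of $L^\infty L^2$. As $N$ is $C^2$ and $H^3\subset L^\infty$, \eqref{sobolev} gives $\|\partial_tN(u)\|_{H^1}\lesssim R^p$. The image $\tilde u$ of $u$ by Duhamel's formula thus satisfies
$$
\|\partial_t\tilde u\|_{L^\infty H^1}\leq\|\Delta u_0-N(u_0)\|_{H^1}+CTR^p,
$$
and $\Delta\tilde u=N(u)-i\partial_t\tilde u$ obeys a similar bound. So, for $R$ large and $T$ small depending only on $\|u_0\|_{H^3}$, this map preserves the set and is a contraction. Duhamel's formula shows that $\partial_tu$ is continuous with values in $H^1$. By the equation, $u$ is continuous with values in $H^3$. Uniqueness follows from an $L^2$ estimate, and the conservation laws from direct differentiation.\qed

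\end{document}
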